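\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\partial_t}
\newcommand{\tm}{T_{\mathrm{max}}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\begin{document}
\title{Finite-time blowup in arbitrary domains for the quasilinear fully parabolic chemotaxis system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fully parabolic Keller--Segel system with diffusion of order $u^{m-1}$ and sensitivity of order $u^q$. In dimensions $n\geq2$, finite-time blowup for this quasilinear system has been known only under radial symmetry. We prove that it occurs in every smooth bounded domain, for every mass and every initial signal, if $m<1$, $q>0$, $-1<m-q<\frac{n-2}{n+2}$ and $2\leq n\leq6$. A corresponding range is covered in higher dimensions. The blowup points can be prescribed, and we determine the rate and the profile of the singularity. In particular, in every three-dimensional domain the volume-filling model of Painter and Hillen with $Q(u)=(1+u)^{-k}$, $k>0$, has solutions blowing up in finite time if and only if $k<1$. The proof constructs self-similar solutions of a parabolic-elliptic limit problem and carries them over to the fully parabolic system by a degree argument.
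\end{abstract}

\section{Introduction}\label{section_introduction}

Our subject is the quasilinear Keller--Segel problem
\begin{align}\label{P}
\begin{cases}
\dt u=\nabla\cdot\left(a(u)\nabla u-S(u)\nabla v\right)&\mathrm{in}\ (0,T)\times\Omega,\\[1mm]
\dt v=\Delta v-v+u&\mathrm{in}\ (0,T)\times\Omega,\\[1mm]
\partial_\nu u=\partial_\nu v=0&\mathrm{on}\ (0,T)\times\partial\Omega,\\[1mm]
u(0,\cdot)=u_0,\quad v(0,\cdot)=v_0&\mathrm{in}\ \Omega,
\end{cases}
\end{align}
where $\Omega\subset\R^n$, $n\geq2$, is a bounded domain with smooth boundary. The functions $a,S\in C^\infty[0,\infty)$ satisfy $a>0$, $S\geq0$ and $S(0)=0$. We assume that for some $a_0,S_0,\delta>0$ and $m,q\in\R$, as $s\to\infty$,
\begin{equation}\label{H}
\begin{aligned}
a(s)&=a_0s^{m-1}\left(1+O(s^{-\delta})\right),&a'(s)&=O(s^{m-2}),\\
S(s)&=S_0s^{q}\left(1+O(s^{-\delta})\right),&S'(s)&=S_0s^{q-1}\left(q+o(1)\right).
\end{aligned}
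\end{equation}
Since $a_0$ and $S_0$ are arbitrary, any positive relaxation time in front of $\dt v$ is included after a rescaling of time. The standard example is
\begin{equation}\label{proto}
a(u)=(1+u)^{m-1},\qquad S(u)=u(1+u)^{q-1}.
\end{equation}
A second one is the volume-filling model of Painter and Hillen \cite{PH},
\begin{equation}\label{vf}
a(u)=Q(u)-uQ'(u),\qquad S(u)=uQ(u),\qquad Q(u)=(1+u)^{-k},\quad k>0,
\end{equation}
for which $m=q=1-k$.

For \eqref{proto} all solutions are bounded if $m-q>\frac{n-2}{n}$, see \cite{TW,ISY}. In dimension $1$ the borderline case $m=0$, $q=1$ is still free of blowup. This was proved by Cie\'slak and Fujie \cite{CF}; see \cite{BCFS,CaF2} for later developments and \cite{CL} for blowup with weaker diffusion. If $n\geq2$ and $m-q<\frac{n-2}{n}$, unbounded solutions exist in balls \cite{W10}. They need not blow up in finite time. Indeed, by \cite{W19}, all solutions are global in any domain when $S$ is bounded and $a$ decays at most algebraically, in particular when $q\leq0$.

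Finite-time blowup was obtained for $m=q=1$ in \cite{HV,W13}, for supercritical exponents with $\max\{m,q\}\geq1$ by Cie\'slak and Stinner \cite{CS1,CS2,CS3}, and in a critical case in \cite{LM}. Cao and Fuest \cite{CaF1} extended the supercritical range to those $q>0$ with
\[
(1-\max\{m,q\})\,n(n-1)<2\,(n(m-q)+1)_+.
\]
For \eqref{vf} in dimension $3$ this reaches $k<\frac13$. All these results for $n\geq2$ concern radially symmetric solutions, and the proofs use the symmetry in an essential way. To our knowledge, finite-time blowup in a general domain has not been established for any quasilinear version of \eqref{P}. Moreover, the energy method of \cite{W13,CS1,CS2,CS3,LM,CaF1} identifies neither the rate nor the shape of the singularity.

We address both questions in the regime $m<1$, $q>0$. Set
\begin{equation}\label{exponents}
\alpha:=\frac{2}{1+q-m},\qquad h:=\alpha q\in(0,2),\qquad\beta:=\frac1h .
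\end{equation}
Our main result reads as follows.

\begin{theo}\label{main_theorem}
Let $n\geq2$ and assume \eqref{H} with $m<1$, $q>0$ and
\begin{equation}\label{range}
\max\Big\{1,\ \frac n2-\sqrt{n-1}\Big\}<\alpha<\frac{n+2}{2}.
\end{equation}
Then there are $\eta>0$ and a smooth positive function $U$ on $[0,\infty)$, with $r^\alpha U(r)\to L\in(0,\infty)$ as $r\to\infty$, such that the following holds.

Let $\Omega\subset\R^n$ be any smooth bounded domain, let $x_1,\dots,x_J\in\Omega$ be distinct, and put $d(x):=\min_j|x-x_j|$. Let $\tilde u_0,v_0\in C^1(\overline\Omega)$ with $\tilde u_0>0$ and $v_0\geq0$ in $\overline\Omega$, and let $1\leq p<n/\alpha$ and $\eps_0>0$. For every sufficiently small $T>0$ there is a positive $u_0\in C^1(\overline\Omega)$ with
\[
\int_\Omega u_0=\int_\Omega\tilde u_0,\qquad\|u_0-\tilde u_0\|_{L^p(\Omega)}\leq\eps_0,
\]
such that the solution of \eqref{P} blows up at time $T$, exactly at the points $x_1,\dots,x_J$. More precisely, uniformly in $[0,T)\times\Omega$,
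\begin{equation}\label{asym}
u(t,x)=\frac{1}{(T-t)^{1/q}}\,U\Big(\frac{d(x)}{(T-t)^\beta}\Big)\Big(1+O\big((d(x)+(T-t)^\beta)^\eta\big)\Big).
\end{equation}
The limit $u(T,x):=\lim_{t\nearrow T}u(t,x)$ exists whenever $d(x)>0$, and $d(x)^\alpha u(T,x)\to L$ as $d(x)\to0$.
\end{theo}

For $2\leq n\leq6$ condition \eqref{range} means $-1<m-q<\frac{n-2}{n+2}$. In the plane this range extends up to the critical line. For $m=q$ we have $\alpha=2$, and \eqref{range} means $3\leq n\leq9$. Together with the global existence theorem of \cite{W19} quoted above, this gives two sharp statements.

\begin{coro}\label{cor}
Let $\Omega\subset\R^n$ be any smooth bounded domain and let $M>0$.
\begin{itemize}
\item[(i)] If $3\leq n\leq9$, the volume-filling model \eqref{vf} has a solution of mass $M$ blowing up in finite time if and only if $k<1$.
\item[(ii)] If $2\leq n\leq6$, $m<1$ and $-1<m-q<\frac{n-2}{n+2}$, the model \eqref{proto} has a solution of mass $M$ blowing up in finite time if and only if $q>0$.
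\end{itemize}
\end{coro}

The exponent $\alpha$ also appears in \cite{Fu}, where it is shown for \eqref{proto} with $m-q>-1$, in a ball, that an $L^p$ bound with $p>n/\alpha$ excludes blowup. Our solutions are bounded in $L^p$ for every $p<n/\alpha$, so this exponent cannot be lowered in the range \eqref{range}. The theorem does not cover the whole supercritical region: it says nothing about $m\geq1$ or about $\alpha$ outside \eqref{range}. We also make no claim that the constructed solutions are stable.

The proof starts from a separation of time scales. In \eqref{asym} a core of radius $\lambda$ collapses in time $\lambda^h$, while the signal adjusts to it in time $\lambda^2$. Since $m<1$ means $h<2$, the second equation becomes elliptic near the singularity. In Section \ref{section_profile} we construct self-similar solutions of the resulting limit problem. In Section \ref{section_linear} we show that they have only finitely many unstable directions, radial or not. In Section \ref{section_proof} these directions are removed by prescribing them at a final time $t_1$ and letting $t_1$ increase to $T$. No explicit spectral information is needed.

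Several of the underlying ideas come from other problems. Our profiles are found near a singular steady state, around which the regular ones oscillate in the range discovered by Joseph and Lundgren \cite{JL}. This mechanism is known for the semilinear heat equation \cite{T,BQ,CRS} and for the parabolic-elliptic system with $m=q=1$ \cite{HMV,Se,NWZ}. The stability of a self-similar solution of the latter system is studied in \cite{GS,LZ}. Removing finitely many unstable modes by a topological argument goes back to works such as \cite{BK,MZ}. Our a priori estimate is proved by rescaling and a Liouville theorem, in the manner of \cite{Si}.

\section{Preliminaries}\label{section_preliminaries}

We write $\jy:=(1+|y|^2)^{1/2}$, and $f\asymp g$ means $C^{-1}g\leq f\leq Cg$. Radial functions are identified with functions of $r=|y|$. The local theory is due to Amann, see \cite{A90} and \cite[Theorems 14.4, 14.6 and 15.5]{A93}.

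\begin{lemma}\label{local}
For nonnegative $u_0,v_0\in W^{1,n+1}(\Omega)$, problem \eqref{P} has a unique maximal solution $(u,v)\in C([0,\tm);W^{1,n+1}(\Omega;\R^2))$. It is nonnegative, and classical for $t>0$. If $\tm<\infty$, then $u$ is unbounded. If $t_1<\tm$ and a sequence of nonnegative data converges to $(u_0,v_0)$ in $W^{1,n+1}$, then the corresponding solutions eventually exist on $[0,t_1]$ and converge to $(u,v)$ uniformly on $[0,t_1]\times\overline\Omega$.
\end{lemma}

Let $\cP(s):=e^{s(\Delta-1)}$ with Neumann boundary conditions, and let $d$ be as in Theorem \ref{main_theorem}.

\begin{lemma}\label{heat}
Let $0\leq\mu<n$. There is $C>0$ such that, whenever $0<\ell\leq1$ and $|g|\leq(d+\ell)^{-\mu}$ in $\Omega$,
\[
|\nabla\cP(s)g|\leq Cs^{-1/2}(d+\ell+\sqrt s)^{-\mu}\qquad\mbox{in }\Omega\mbox{ for all }s>0.
\]
Moreover, $\|\nabla\cP(s)g\|_{L^\infty}\leq C\|g\|_{C^1}$ for $g\in C^1(\overline\Omega)$ and $0<s\leq1$.
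\end{lemma}
\begin{proof}
For $s\leq1$ the Neumann heat kernel satisfies
\[
|\nabla_xK(s,x,z)|\leq Cs^{-(n+1)/2}e^{-c|x-z|^2/s},
\]
see \cite{EI}. We have $(d+\ell)^{-\mu}\leq\sum_j(|\cdot-x_j|+\ell)^{-\mu}$. Since $\mu<n$, the Gaussian average of $(|\cdot|+\ell)^{-\mu}$ at scale $\sqrt s$ is at most $C(|\cdot|+\ell+\sqrt s)^{-\mu}$. This proves the first claim for $s\leq1$. For $s>1$ we use $\|\nabla\cP(s)g\|_{L^\infty}\leq Ce^{-s}\|g\|_{L^1}$. The second claim follows from the same kernel bound and $\int_\Omega\nabla_xK\,dz=0$.
\end{proof}

Finally, we recall the De Giorgi--Nash estimate up to the parabolic boundary, see \cite[Chapter III, \S10]{LSU} and \cite[Chapter VI]{Li}.

\begin{lemma}\label{DGN}
Let $x_*\in\overline\Omega$, $0<r\leq1+\mathrm{diam}\,\Omega$, $D:=B_{1/2}\cap r^{-1}(\Omega-x_*)$ and $-1\leq t_0<0$. Let $\phi$ be a continuous weak solution of
\[
\dt\phi=\nabla\cdot(b\nabla\phi+F)+G\qquad\mbox{in }(t_0,0)\times D,
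\]
with zero normal flux on $B_{1/2}\cap r^{-1}(\partial\Omega-x_*)$. Assume that
\[
\Lambda^{-1}\leq b\leq\Lambda,\qquad\|\phi\|_{L^\infty}+\|F\|_{L^{n+3}}+\|G\|_{L^{n+3}}\leq\Lambda.
\]
If $t_0>-1$, assume also that $|\nabla\phi(t_0,\cdot)|\leq\Lambda$. Then
\[
|\phi(t,x)-\phi(0,0)|\leq C(|x|+|t|^{1/2})^\vartheta\qquad\mbox{in }[t_0,0]\times D,
\]
where $C,\vartheta>0$ depend only on $\Lambda$ and $\Omega$.
\end{lemma}

\section{New self-similar profiles}\label{section_profile}

From now on the assumptions of Theorem \ref{main_theorem} are in force. Note that $1<\alpha<n$ and $\alpha(1-m)=2-h$. The limit problem is
\begin{equation}\label{limit}
\dt u=\nabla\cdot\left(a_0u^{m-1}\nabla u-S_0u^q\nabla v\right),\qquad-\Delta v=u\qquad\mbox{in }\R^n.
\end{equation}
For a radial function $U$, let
\[
W(r):=n\int_0^1U(rs)s^{n-1}\,ds
\]
be its mean over $B_r$, so that $rW'=n(U-W)$. With $\lambda=\lambda(t):=(T-t)^\beta$ we put
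\begin{equation}\label{star}
u^*:=\lambda^{-\alpha}U\Big(\frac x\lambda\Big),\qquad w^*:=\lambda^{-\alpha}W\Big(\frac x\lambda\Big),\qquad v^*:=\frac1n\int_{|x|}^1r\,w^*(t,r)\,dr .
\end{equation}
Then $\nabla v^*=-xw^*/n$ and $-\Delta v^*=u^*$. With $\theta:=1-\alpha/n$ we also have
\begin{equation}\label{wt}
\dt w^*=n\beta\lambda^{-\alpha-h}(U-\theta W)\Big(\frac x\lambda\Big).
\end{equation}
Averaging the first equation of \eqref{limit} over balls, we see that $(u^*,v^*)$ solves \eqref{limit} provided that
\begin{equation}\label{ode}
a_0U^{m-1}U'=r\Big(\beta(U-\theta W)-\frac{S_0}nU^qW\Big).
\end{equation}

\begin{prop}\label{profile}
Equation \eqref{ode} has a positive radial solution $U\in C^\infty(\R^n)$ such that $r^\alpha U(r)\to L\in(0,\infty)$ as $r\to\infty$ and
\begin{equation}\label{Ubounds}
U\asymp W\asymp\jy^{-\alpha},\qquad|D^iU|\leq C\jy^{-\alpha-i}\ \ (i=1,2),\qquad|U-\theta W|\leq C\jy^{-\alpha-h}.
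\end{equation}
\end{prop}
\begin{proof}
Rescaling $U$ and $r$ by constants, we may assume that $a_0=S_0=1$.

\emph{Step 1: a planar system.} We look for a solution $U_\rho$ with $U_\rho(0)=\rho$ large. If $U_\rho(r)=\rho\,\tilde U(\rho^{1/\alpha}r)$, then $\tilde U(0)=1$, and $\tilde U$ solves \eqref{ode} with $\beta$ replaced by $\beta\rho^{-q}$. The integrated form of this equation is solved near $r=0$ by contraction. The solution is a smooth function of $r^2$ and depends continuously on the parameter $\rho^{-q}\in[0,\infty)$. We denote by $\tilde U_\infty$ the solution for the parameter value $0$.

In the variables $\tau=\log r$, $X=r^\alpha W$ and $Z=r^\alpha U$, equation \eqref{ode} becomes
\begin{equation}\label{planar}
\dot X=n(Z-\theta X),\qquad\dot Z=\alpha Z-\frac1nZ^{2/\alpha}X+\beta e^{h\tau}Z^{1-m}(Z-\theta X).
\end{equation}
It has the equilibrium $(X_*,Z_*)$ given by $Z_*^{2/\alpha}=\alpha(n-\alpha)$ and $\theta X_*=Z_*$. Passing from $U_\rho$ to $\tilde U$ shifts $\tau$ by $\alpha^{-1}\log\rho$. The function $\tilde U_\infty$ gives an orbit of the autonomous system obtained by dropping the last term in \eqref{planar}.

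\emph{Step 2: the autonomous orbit.} With $P:=\alpha Z^{1-2/\alpha}-X/n$, the autonomous system reads
\[
\dot Z=Z^{2/\alpha}P,\qquad\dot P=-(n+2-2\alpha)P-Z^{1-2/\alpha}\big(Z^{2/\alpha}-Z_*^{2/\alpha}\big).
\]
Let $V(Z):=\int_{Z_*}^Zs^{1-4/\alpha}(s^{2/\alpha}-Z_*^{2/\alpha})\,ds\geq0$. Then
\[
\frac{d}{d\tau}\Big(\frac12P^2+V(Z)\Big)=-(n+2-2\alpha)P^2\leq0 .
\]
We have $V(\infty)=\infty$ because $\alpha>1$, and $V(0+)=\infty$ if $\alpha\leq2$. If $\alpha>2$, then along the orbit of $\tilde U_\infty$ the energy tends to $V(0+)$ as $\tau\to-\infty$. Since $P>0$ for very negative $\tau$, the energy is strictly less than $V(0+)$ at finite times. In both cases every forward half of this orbit lies in a compact subset of $\{Z>0\}$. By LaSalle's principle the orbit converges to $(X_*,Z_*)$.

The characteristic polynomial at this point is $\mu^2+(n+2-2\alpha)\mu+2(n-\alpha)$. Its discriminant $4\alpha^2-4n\alpha+(n-2)^2$ is negative when $|\alpha-n/2|<\sqrt{n-1}$, and this holds by \eqref{range}. So the eigenvalues are $-\mu_1\pm i\mu_2$ with $\mu_1,\mu_2>0$.

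\emph{Step 3: a spiral.} In a suitable linear coordinate $z\in\mathbb C$ centered at the equilibrium, the full system \eqref{planar} takes the form
\[
\dot z=(-\mu_1+i\mu_2)z+O\big(|z|^2+e^{h\tau}|z|\big).
\]
Fix $\delta_1>0$ and $\tau_1\in\R$ such that, for $0<|z|\leq\delta_1$ and $\tau\leq\tau_1$,
\[
\frac{d}{d\tau}\log|z|\leq-\frac{\mu_1}2,\qquad\frac{d}{d\tau}\arg z\geq\frac{\mu_2}2 .
\]
Let $z(\tau;\rho)$ correspond to $U_\rho$. By Steps 1 and 2 there is a constant $\ell$ with the following property. For $\tau_\rho:=\ell-\alpha^{-1}\log\rho$, the point $z(\tau_\rho;\rho)$ converges as $\rho\to\infty$ to a point of $\{0<|z|<\delta_1\}$.

We integrate the two inequalities over $[\tau_\rho,\tau_1]$, whose length tends to infinity. On any fixed interval $[\tau_1,\tau_0]$ we have $|\dot z|\leq C|z|$ near $z=0$. Consequently, for every fixed $\tau_0\geq\tau_1$, the continuous curve $\rho\mapsto z(\tau_0;\rho)$ is defined for large $\rho$, avoids $0$, converges to $0$, and has argument tending to $+\infty$.

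\emph{Step 4: selection of $\rho$.} Put $\xi:=X-X_*$ and $\zeta:=Z-\theta X$. Fix a neighborhood of the equilibrium in which $X\asymp Z\asymp1$. There
\begin{equation}\label{outer}
\dot\xi=n\zeta,\qquad\dot\zeta=\beta e^{h\tau}Z^{1-m}\zeta+g(\xi,\zeta),
\end{equation}
where $g$ is smooth and $g(0,0)=0$. For $K>0$ consider the shrinking sectors
\[
\Sigma_\tau:=\{\xi>0,\ |\zeta|\leq Ke^{-h\tau}\xi\},\qquad\tau\geq\tau_0,
\]
where $\tau_0\geq\tau_1$ is chosen so that $Ke^{-h\tau_0}\leq1$. On the sides $\zeta=\pm Ke^{-h\tau}\xi$ we have
\[
\frac{d}{d\tau}\frac\zeta\xi=\pm\beta KZ^{1-m}+O(1),
\]
with $O(1)$ independent of $K$. We fix $K$ so large that a trajectory which reaches a side leaves the sector transversally. As long as a trajectory stays in $\Sigma_\tau$, we have $|\dot\xi|\leq nKe^{-h\tau}\xi$, and hence $|\log(\xi(\tau)/\xi(\tau_0))|\leq n/h$. So if it starts close enough to the equilibrium, it remains in the chosen neighborhood and can leave $\Sigma_\tau$ only through a side.

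By Step 3 there is an interval $[\rho_1,\rho_2]$ of arbitrarily large values of $\rho$ along which $z(\tau_0;\rho)$ crosses $\Sigma_{\tau_0}$ from one side to the other. The sets of $\rho\in[\rho_1,\rho_2]$ for which the trajectory first leaves through the upper, respectively the lower, side are relatively open, disjoint and nonempty. Hence for some $\rho$ the trajectory stays in $\Sigma_\tau$ for all $\tau\geq\tau_0$. For this $\rho$ we have $\zeta=O(e^{-h\tau})$, and $X$ and $Z$ have positive limits. This proves all claims except the bounds for the derivatives.

\emph{Step 5: derivatives.} By \eqref{outer}, $\dot\zeta$ and $\dot Z$ are bounded for $\tau\geq\tau_0$. Differentiating \eqref{outer} gives
\[
\ddot\zeta=\beta e^{h\tau}Z^{1-m}\dot\zeta+O(1).
\]
Suppose that $|\dot\zeta|>K'e^{-h\tau}$ at some time, with $K'$ large. Then $\frac d{d\tau}|\dot\zeta|\geq1$ from that time on, which is impossible. Thus $\dot\zeta=O(e^{-h\tau})$, and $\ddot\zeta$ is bounded. Since $Z=\zeta+\theta X$, the function $\ddot Z$ is bounded too. The bounds for $DU$ and $D^2U$ follow from $U=r^{-\alpha}Z$.
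\end{proof}

We fix such a profile. In the rest of the paper \eqref{range} is used only through $1<\alpha<n$.

\section{Linearized problem}\label{section_linear}

We choose the constants
\begin{equation}\label{eta0}
\sigma:=\min\Big\{\frac{\alpha-1}{2},\frac1{2(n+3)}\Big\},\qquad\eta_0:=\min\{\alpha\delta,(2-h)\sigma\},\qquad\gamma_0:=\alpha-\eta_0 .
\end{equation}
Then $1<\gamma_0<n$. Let $Y$ be the space of $\varphi\in C(\R^n)$ with $\jy^{\gamma_0}\varphi\to0$ at infinity, normed by $\|\varphi\|:=\sup\jy^{\gamma_0}|\varphi|$. For $\varphi\in Y$ the Newtonian field
\[
\cG\varphi(y):=-\frac1{|\mathbb S^{n-1}|}\int_{\R^n}\frac{y-z}{|y-z|^n}\,\varphi(z)\,dz
\]
is continuous and satisfies
\[
|\cG\varphi|\leq C\|\varphi\|\jy^{1-\gamma_0},\qquad\nabla\cdot\cG\varphi=-\varphi,\qquad\Delta\cG\varphi=-\nabla\varphi .
\]
The linearization of \eqref{limit} at $(u^*,v^*)$ is
\begin{equation}\label{lin}
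\dt\phi=\Delta\big(a_0(u^*)^{m-1}\phi\big)-\nabla\cdot\big(qS_0(u^*)^{q-1}\phi\,\nabla v^*+S_0(u^*)^q\,\cG\phi\big).
\end{equation}
We write $\phi=\lambda^{-\alpha}\varphi(s,y)$, where $s=-\log(T-t)$ and $y=x/\lambda$. Then \eqref{lin} becomes
\begin{equation}\label{linss}
\partial_s\varphi=\cA\varphi-S_0\nabla(U^q)\cdot\cG\varphi,\qquad\cA:=a_0U^{m-1}\Delta+(B-\beta y)\cdot\nabla+c-\alpha\beta,
\end{equation}
where
\[
B:=2a_0\nabla(U^{m-1})+\frac{qS_0}nU^{q-1}Wy,\qquad c:=a_0\Delta(U^{m-1})+\frac{qS_0}n\nabla\cdot(U^{q-1}Wy)+S_0U^q .
\]
By \eqref{Ubounds},
\begin{equation}\label{coeff}
U^{m-1}\asymp\jy^{2-h},\quad|B|\leq C\jy^{1-h},\quad|c|\leq C\jy^{-h},\quad|\nabla(U^q)|\leq C\jy^{-1-h}.
\end{equation}

\begin{lemma}\label{semigroup}
Equation \eqref{linss} generates a strongly continuous semigroup $\cT(s)$ on $Y$. Every distributional solution which is continuous with values in $Y$ is an orbit of $\cT$. The spectrum of $\cT(1)$ in $\{|z|>e^{-\beta\eta_0/2}\}$ consists of isolated eigenvalues of finite algebraic multiplicity.
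\end{lemma}
\begin{proof}
By \eqref{coeff}, for every $\mu\in\R$,
\[
\jy^{\mu}\cA\jy^{-\mu}\to-\beta(\alpha-\mu)\qquad\mbox{as }|y|\to\infty .
\]
We can therefore choose $0\leq c_1\in C_c^\infty(\R^n)$ so that $\cA_0:=\cA-c_1$ satisfies
\begin{equation}\label{barriers}
\cA_0\jy^{-\gamma_0}\leq-\frac{\beta\eta_0}2\jy^{-\gamma_0},\qquad\cA_0\jy^{-\mu}\leq C_\mu\jy^{-\mu}\quad(\mu\in\R).
\end{equation}
The barrier with $\mu=-1$ gives the comparison principle for bounded solutions of $\partial_s\varphi=\cA_0\varphi$. Such solutions are obtained as limits of solutions of Dirichlet problems in large balls. Let $\cT_0(s)$ be the solution operator.

For $f\in C_c^\infty(\R^n)$, comparison with the barriers \eqref{barriers} shows that $\cT_0(s)f$ decays faster than any power and that
\[
\|\cT_0(s)f\|\leq e^{-\beta\eta_0s/2}\|f\|,\qquad\|\cT_0(s)f-f\|\leq s\|\cA_0f\| .
\]
By density, $\cT_0$ is a strongly continuous semigroup on $Y$ with $\|\cT_0(s)\|\leq e^{-\beta\eta_0s/2}$.

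The remaining part of \eqref{linss} is $\cK\varphi:=c_1\varphi-S_0\nabla(U^q)\cdot\cG\varphi$. It gains decay:
\[
|\cK\varphi|\leq C\|\varphi\|\jy^{-\gamma_0-h}.
\]
In particular $\cK$ is bounded on $Y$, and $\cT$ is defined by Duhamel's formula
\[
\cT(s)=\cT_0(s)+\int_0^s\cT_0(s-s')\,\cK\,\cT(s')\,ds' .
\]
If $\|f\|\leq1$, then $|(\cT(1)-\cT_0(1))f|\leq C\jy^{-\gamma_0-h}$ by \eqref{barriers}. By interior parabolic estimates these functions are also locally equicontinuous. Hence $\cT(1)-\cT_0(1)$ is compact on $Y$, and the claim about the spectrum follows from the analytic Fredholm theorem.

Finally, let $\varphi\in C([s_1,s_2];Y)$ be a distributional solution. The function
\[
\varphi(s)-\cT_0(s-s_1)\varphi(s_1)-\int_{s_1}^s\cT_0(s-s')\cK\varphi(s')\,ds'
\]
is bounded and continuous, vanishes at $s_1$, and solves the equation with $\cA_0$ in distributions. It is therefore smooth for $s>s_1$, and it vanishes by comparison. Thus $\varphi(s)=\cT(s-s_1)\varphi(s_1)$.
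\end{proof}

We fix $\eta\in(0,\eta_0/2)$ such that $\cT(1)$ has no spectrum on the circle $|z|=e^{-\beta\eta}$, and we put
\[
\gamma:=\alpha-\eta>\gamma_0 .
\]
Let $\Pi$ be the Riesz projection onto the part of the spectrum outside this circle. It is real, has finite rank, and commutes with $\cT(s)$. On $\mathrm{Ran}\,\Pi$ the semigroup extends to a group. There is $\omega>0$ such that, for $s\geq0$,
\begin{equation}\label{dich}
\|\cT(s)(1-\Pi)\|\leq Ce^{-(\beta\eta+\omega)s},\qquad\|\cT(-s)\Pi\|\leq Ce^{(\beta\eta-\omega)s}.
\end{equation}

Since $\gamma_0<n$, we have $R^{-n}f(\cdot/R)\to0$ in $Y$ as $R\to\infty$ for every $f\in C_c^\infty(\R^n)$. So the test functions with integral zero are dense in $Y$. We can thus fix a finite-dimensional space $E$ of such functions for which
\begin{equation}\label{E}
\Pi:E\to\mathrm{Ran}\,\Pi\quad\mbox{is an isomorphism.}
\end{equation}
All elements of $E$ are supported in some ball $B_{R_0}$. The following Liouville property is the only fact about \eqref{linss} that we shall use.

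\begin{prop}\label{liouville}
Let $I\subset\R$ be a closed interval, possibly unbounded or a single point. Let $\varphi\in C(I\times\R^n)$ solve \eqref{linss} in distributions in the interior of $I\times\R^n$, with
\[
|\varphi(s,y)|\leq e^{-\beta\eta s}\jy^{-\gamma}.
\]
If $I$ has a left endpoint $s_-$, assume that $\varphi(s_-)\in E$. If $I$ has a right endpoint $s_+$, assume that $\Pi\varphi(s_+)=0$. Then $\varphi\equiv0$.
\end{prop}
\begin{proof}
Since $\gamma>\gamma_0$, we have $\varphi\in C(I;Y)$. So $\varphi$ is an orbit of $\cT$, and $\Pi\varphi(s)=\cT(s-s')\Pi\varphi(s')$ for $s\leq s'$ in $I$. Taking $s'=s_+$, or letting $s'\to\infty$ and using \eqref{dich}, we get $\Pi\varphi\equiv0$.

If there is a left endpoint, then $\varphi(s_-)=0$ by \eqref{E}, and we are done. Otherwise \eqref{dich} gives
\[
\|\varphi(s)\|\leq Ce^{-(\beta\eta+\omega)(s-s')}e^{-\beta\eta s'}\to0\qquad\mbox{as }s'\to-\infty.\qedhere
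\]
\end{proof}

\section{Proof of Main theorem}\label{section_proof}

We begin with an approximate solution. Let $r_1\in(0,1)$ be so small that the balls $B_{2r_1}(x_j)$ are disjoint and contained in $\Omega$. Take $\chi\in C_c^\infty(B_{r_1})$ with $0\leq\chi\leq1$ and $\chi=1$ in $B_{r_1/2}$. The subscript $j$ on $\chi$, $u^*$, $v^*$ and on the flux
\[
H^*:=a_0(u^*)^{m-1}\nabla u^*-S_0(u^*)^q\nabla v^*
\]
denotes translation to $x_j$. For $T\in(0,1)$ we set
\[
\bar u:=\sum_j\chi_ju_j^*+c_T\Big(1-\sum_j\chi_j\Big)\tilde u_0,\qquad\bar v:=\sum_j\chi_jv_j^*,
\]
where the constant $c_T$ is determined by $\int_\Omega\bar u(0,\cdot)=\int_\Omega\tilde u_0$. We have $u^*\leq C|x|^{-\alpha}$ and $\alpha p<n$. Therefore $c_T\to1$ and $\bar u(0,\cdot)\to\tilde u_0$ in $L^p(\Omega)$ as $r_1\to0$, uniformly in $T$. We fix $r_1$ so that
\begin{equation}\label{close}
\frac12\leq c_T\leq2,\qquad\|\bar u(0,\cdot)-\tilde u_0\|_{L^p(\Omega)}\leq\frac{\eps_0}2 .
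\end{equation}
From now on the constants $C$ may depend on $r_1$ and on the given data. They do not depend on $T$, nor on the parameters $e$ and $t_1$ introduced below.

The local length scale is
\[
\vr(t,x):=\big(d(x)^2+\lambda(t)^2\big)^{1/2}.
\]
It is bounded, $1$-Lipschitz in $x$, and decreasing in $t$. By \eqref{Ubounds} and \eqref{wt}, in $B_{r_1}$ we have $|w^*|+|\dt w^*|\leq C(|x|+\lambda)^{-\alpha-h}$. Since $\eta_0\leq2-h$, integration in \eqref{star} gives $|v^*|+|\dt v^*|\leq C(|x|+\lambda)^{-\gamma_0}$ there. Consequently,
\begin{equation}\label{barbounds}
\begin{gathered}
\bar u\asymp\vr^{-\alpha},\qquad|\nabla\bar u|\leq C\vr^{-\alpha-1},\qquad|\nabla\bar v|\leq C\vr^{1-\alpha},\\
|\bar v-\Delta\bar v|\leq C\vr^{-\alpha},\qquad|\bar u+\Delta\bar v-\bar v-\dt\bar v|\leq C\vr^{-\gamma_0}.
\end{gathered}
\end{equation}

Next we introduce the initial data. Put
\[
\eps:=T^\kappa,\qquad\kappa:=\min\Big\{\frac1{4(n+3)},\frac{\eta_0}{4h}\Big\}.
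\]
On $E^J$ we use the norm $|e|:=\max_j\sup_y\jy^\gamma|e_j(y)|$. For $|e|<2\eps$ let $(u,v)$ be the solution of \eqref{P} with the given $v_0$ and
\begin{equation}\label{data}
u_0(x):=\bar u(0,x)+\sum_j\lambda(0)^{-\gamma}\,e_j\Big(\frac{x-x_j}{\lambda(0)}\Big).
\end{equation}
We take $T$ so small that $R_0\lambda(0)<r_1/2$ and $2\eps\vr^{-\gamma}\leq\bar u/2$. Then $u_0>0$, and $u_0$ has the same mass as $\tilde u_0$.

Write $\phi:=u-\bar u$. For $t_1<\min\{T,\tm(e)\}$ define
\begin{align*}
N(e,t_1)&:=\max_{[0,t_1]\times\overline\Omega}\vr^\gamma|\phi|,\\
\Theta(e,t_1)&:=\Big(\Pi\big[\lambda(t_1)^\gamma\,(\chi_j\phi)\big(t_1,x_j+\lambda(t_1)\,\cdot\,\big)\big]\Big)_{j=1}^J\in(\mathrm{Ran}\,\Pi)^J .
\end{align*}
Both maps are continuous by Lemma \ref{local}. At the initial time,
\begin{equation}\label{initial}
N(e,0)=|e|,\qquad\Theta(e,0)=(\Pi e_j)_{j=1}^J .
\end{equation}

In the next two lemmas we assume that $N(e,t_1)\leq\eps$, and we work on $[0,t_1]$. In particular $u\asymp\vr^{-\alpha}$. We split the signal as
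\[
v=\bar v+\psi_1+\psi_2,\qquad\psi_1(t):=\int_0^t\cP(t-t')\phi(t')\,dt' .
\]

\begin{lemma}\label{signal}
We have
\[
|\nabla\psi_1|\leq C\eps\vr^{1-\gamma},\qquad|\nabla\psi_2|\leq C\vr^{1-\gamma_0}\big(1+(\vr^h/t)^\sigma\big).
\]
\end{lemma}
\begin{proof}
For $t'\leq t$ we have $|\phi(t')|\leq\eps\vr(t)^{-\gamma}$. Since $\gamma>1$, Lemma \ref{heat} gives
\[
|\nabla\psi_1|\leq C\eps\int_0^\infty s^{-1/2}(\vr+\sqrt s)^{-\gamma}\,ds\leq C\eps\vr^{1-\gamma}.
\]
With $f:=\bar u+\Delta\bar v-\bar v-\dt\bar v$, the second part is
\[
\psi_2(t)=\int_0^t\cP(t-t')f(t')\,dt'+\cP(t)v_0-\int_t^\infty\cP(s)(\bar v-\Delta\bar v)(0)\,ds .
\]
Here the last integral equals $\cP(t)\bar v(0)$. By \eqref{barbounds} and Lemma \ref{heat}, the gradients of the three terms are bounded by $C\vr^{1-\gamma_0}$, by $C$ and by $C(\vr+\sqrt t)^{1-\alpha}$, respectively. Finally, by \eqref{eta0},
\[
(\vr+\sqrt t)^{1-\alpha}\leq\vr^{1-\alpha}(\vr^2/t)^\sigma\leq C\vr^{1-\gamma_0}(\vr^h/t)^\sigma.\qedhere
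\]
\end{proof}

Since $\dt\bar u=\sum_j\chi_j\nabla\cdot H_j^*$, the function $\phi$ solves
\begin{equation}\label{phieq}
\dt\phi=\nabla\cdot\big(a(u)\nabla\phi+F_1+F_2\big)+G
\end{equation}
with zero normal flux on $\partial\Omega$, where
\begin{align*}
F_1&:=(a(u)-a(\bar u))\nabla\bar u-(S(u)-S(\bar u))\nabla\bar v-S(u)\nabla\psi_1,\\
F_2&:=a(\bar u)\nabla\bar u-S(\bar u)\nabla\bar v-\sum_j\chi_jH_j^*-S(u)\nabla\psi_2,\\
G&:=\sum_j\nabla\chi_j\cdot H_j^* .
\end{align*}
By \eqref{H}, the first three terms of $F_2$ add up to $O(\vr^{\alpha\delta+1-\alpha-h})$ in the region $d\leq r_1/2$. Outside this region they are bounded. Hence \eqref{H}, \eqref{barbounds} and Lemma \ref{signal} yield
\begin{equation}\label{Fbounds}
\begin{gathered}
a(u)\asymp\vr^{2-h},\qquad|F_1|\leq C\eps\vr^{1-h-\gamma},\\
|F_2|+\vr|G|\leq C\vr^{1-h-\gamma_0}\big(1+(\vr^h/t)^\sigma\big).
\end{gathered}
\end{equation}

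For $(t_*,x_*)\in[0,t_1]\times\overline\Omega$ and $r:=\vr(t_*,x_*)$, consider the cylinder
\[
D_*:=\{(t,x)\in[0,t_*]\times\overline\Omega:\ t_*-t\leq r^h,\ |x-x_*|<r/2\}.
\]
In $D_*$ we have $\vr\geq r/2$ and $\lambda(t)^h=T-t\leq2r^h$. Thus $\vr\asymp r$ there.

\begin{lemma}\label{holder}
For $(t,x)\in D_*$,
\begin{equation}\label{hol}
|\phi(t,x)-\phi(t_*,x_*)|\leq C\eps r^{-\gamma}\Big(\frac{|x-x_*|}r+\Big(\frac{t_*-t}{r^h}\Big)^{1/2}\Big)^\vartheta .
\end{equation}
Moreover,
\begin{equation}\label{small}
\Big(r^{-n-h}\iint_{D_*}\big(|F_2|+r|G|\big)^{n+3}\Big)^{\frac1{n+3}}\leq C\eps^2r^{1-h-\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
In $D_*$ the variable $t/r^h$ runs over a subinterval of $[0,\infty)$ of length at most $\ell:=\min\{1,T/r^h\}$. Recall that $\sigma\leq\frac1{2(n+3)}$. By \eqref{Fbounds}, the left side of \eqref{small} is at most
\[
Cr^{1-h-\gamma}\,r^{\eta_0-\eta}\,\ell^{\frac1{2(n+3)}}\leq Cr^{1-h-\gamma}\,r^{2\kappa h}\,(T/r^h)^{2\kappa}=C\eps^2r^{1-h-\gamma}.
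\]

Now consider $\eps^{-1}r^\gamma\phi$ as a function of $(t-t_*)/r^h$ and $(x-x_*)/r$. By \eqref{phieq}, \eqref{Fbounds} and \eqref{small}, it satisfies an equation as in Lemma \ref{DGN}, with a uniform constant $\Lambda$. All norms on $E^J$ are equivalent and $|e|\leq\eps$, so $|\nabla\phi(0,\cdot)|\leq C\eps\vr(0,\cdot)^{-\gamma-1}$. This is the bound required when $D_*$ reaches $t=0$, and it also covers the case $t_*=0$. Lemma \ref{DGN} gives \eqref{hol}.
\end{proof}

We can now prove the main a priori estimate.

\begin{prop}\label{apriori}
There is $T_0>0$ with the following property. If $T<T_0$, $N(e,t_1)\leq\eps$ and $\Theta(e,t_1)=0$, then $N(e,t_1)<\eps$.
\end{prop}
\begin{proof}
Otherwise there is a sequence of triples $(T,e,t_1)$ with $T\to0$, $N(e,t_1)=\eps$ and $\Theta(e,t_1)=0$. We suppress the index of the sequence and pass to subsequences freely.

\emph{Step 1: the perturbation is visible in a core.} Choose $(t_*,x_*)$ with $|\phi(t_*,x_*)|=\eps r^{-\gamma}$, where $r=\vr(t_*,x_*)$. Fix $R\geq\max\{1,R_0\}$ such that $CR^{-h\vartheta/2}\leq\frac12$, with the constants of \eqref{hol}.

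If $d(x_*)\leq R\lambda(t_*)$, put $t_2:=t_*$. Otherwise let $t_2$ be the first time in $[0,t_*]$ at which $R\lambda(t_2)\leq d(x_*)$. In the latter case
\[
t_*-t_2\leq T-t_2=\lambda(t_2)^h\leq(r/R)^h .
\]
So in both cases \eqref{hol} gives $|\phi(t_2,x_*)|\geq\frac12\eps r^{-\gamma}$.

We also have $d(x_*)\leq R\lambda(t_2)$. For $t_2>0$ this follows from the choice of $t_2$. For $t_2=0$ it holds because $\phi(0,\cdot)$ vanishes where $d>R_0\lambda(0)$. Writing $\lambda_2:=\lambda(t_2)$, we obtain an index $j$, which we may take to be fixed, such that
\begin{equation}\label{nontrivial}
|x_*-x_j|\leq R\lambda_2,\qquad|\phi(t_2,x_*)|\geq\tfrac12(1+R)^{-\gamma}\eps\lambda_2^{-\gamma}.
\end{equation}

\emph{Step 2: rescaling.} Note that $\lambda_2\leq T^\beta\to0$. Put
\[
\hat x:=\frac{x-x_j}{\lambda_2},\qquad\hat t:=\frac{t-T}{\lambda_2^h},\qquad\hat\phi:=\frac{\lambda_2^\gamma}\eps\,\phi,\qquad\hat g:=\frac{\lambda_2^{\gamma-1}}\eps\,\nabla\psi_1 .
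\]
The interval $[0,t_1]$ becomes an interval containing $\hat t=-1$. These intervals converge to an interval $\hat I\ni-1$ which is relatively closed in $(-\infty,0)$.

Let $\hat\vr:=(|\hat x|^2+|\hat t|^{2\beta})^{1/2}$. On compact subsets of $(-\infty,0)\times\R^n$ we eventually have $|\hat\phi|\leq\hat\vr^{-\gamma}$ and, by Lemma \ref{signal}, $|\hat g|\leq C\hat\vr^{1-\gamma}$. The functions $\hat\phi$ are equicontinuous there by \eqref{hol}. We extend them as constants in time beyond their intervals of definition. Then $\hat\phi\to\phi_\infty$ locally uniformly, and $\hat g\to g_\infty$ locally weakly-$*$ in the interior of $\hat I\times\R^n$. The limits obey the same bounds, and $\phi_\infty(-1,\cdot)\not\equiv0$ by \eqref{nontrivial}.

\emph{Step 3: the limit equation.} The equation for $\psi_1$ gives
\[
\lambda_2^{2-h}\,\partial_{\hat t}\hat g=\Delta\hat g-\lambda_2^2\hat g+\nabla\hat\phi .
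\]
Since $h<2$, we obtain $\Delta g_\infty=-\nabla\phi_\infty$. Thus for almost every time $g_\infty-\cG\phi_\infty$ is harmonic in $\R^n$. It tends to zero at infinity because $\gamma>1$. Hence $g_\infty=\cG\phi_\infty$.

Let $A$ be a primitive of $a$. We rewrite \eqref{phieq} as
\[
\dt\phi=\Delta\big(A(u)-A(\bar u)\big)-\nabla\cdot\big((S(u)-S(\bar u))\nabla\bar v+S(u)\nabla\psi_1\big)+\nabla\cdot F_2+G ,
\]
and multiply this equation by $\eps^{-1}\lambda_2^{\gamma+h}$. A compact set in the new variables is covered by a bounded number of cylinders $D_*$ with $r\asymp\lambda_2$. By \eqref{small}, the contributions of $F_2$ and $G$ are therefore $O(\eps)$ in the sense of distributions.

On such a set we eventually have $\chi_j=1$. Then $\lambda_2^\alpha\bar u$ and $\lambda_2^{\alpha-1}\nabla\bar v$ are exactly the functions $u^*$ and $\nabla v^*$ of \eqref{star} with blowup time $0$. Moreover, $\lambda_2^\alpha(u-\bar u)=\eps\lambda_2^\eta\hat\phi\to0$. By \eqref{H} and the mean value theorem we have, locally uniformly,
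\begin{align*}
\eps^{-1}\lambda_2^{\gamma+h-2}\big(A(u)-A(\bar u)\big)&\to a_0(u^*)^{m-1}\phi_\infty,\\
\eps^{-1}\lambda_2^{\gamma+h-\alpha}\big(S(u)-S(\bar u)\big)&\to qS_0(u^*)^{q-1}\phi_\infty,\\
\lambda_2^hS(u)&\to S_0(u^*)^q .
\end{align*}
It follows that $\phi_\infty$ solves \eqref{lin}, with blowup time $0$, in the interior of $\hat I\times\R^n$.

\emph{Step 4: the endpoints.} Put $s:=-\log|\hat t|$ and
\[
\varphi(s,y):=|\hat t|^{\alpha\beta}\phi_\infty\big(\hat t,|\hat t|^\beta y\big).
\]
This function is continuous on $I\times\R^n$ for a closed interval $I\ni0$. It solves \eqref{linss} and satisfies $|\varphi|\leq e^{-\beta\eta s}\jy^{-\gamma}$.

If $I$ has a left endpoint $s_-$, then by \eqref{data} the function $\varphi(s_-)$ is a multiple of the limit of $e_j/\eps$. So it belongs to $E$.

If $I$ has a right endpoint $s_+$, consider the functions
\[
\eps^{-1}\lambda(t_1)^\gamma(\chi_j\phi)\big(t_1,x_j+\lambda(t_1)\,\cdot\,\big).
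\]
They are bounded by $\jy^{-\gamma}$ and converge locally uniformly to $e^{\beta\eta s_+}\varphi(s_+)$. Since $\gamma>\gamma_0$, they converge in $Y$. They lie in the kernel of $\Pi$ because $\Theta(e,t_1)=0$. Hence $\Pi\varphi(s_+)=0$.

Proposition \ref{liouville} now gives $\varphi\equiv0$. This contradicts $\phi_\infty(-1,\cdot)\not\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
Let $T<T_0$ and $t_*\in(0,T)$. The set
\[
\cO:=\{(e,t_1)\in E^J\times[0,t_*]:\ |e|<\eps,\ t_1<\tm(e),\ N(e,t_1)<\eps\}
\]
is bounded, and it is relatively open by Lemma \ref{local}. Let $(e,t_1)$ belong to its closure. By continuous dependence, the solution corresponding to $e$ satisfies $|\phi|\leq\eps\vr^{-\gamma}$ for $t<\min\{t_1,\tm(e)\}$. It is bounded there because $t_1<T$. Hence $\tm(e)>t_1$ and $N(e,t_1)\leq\eps$. So $\Theta$ is continuous on $\overline\cO$, and by Proposition \ref{apriori} it has no zero on the relative boundary of $\cO$.

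By homotopy invariance, the Brouwer degree of $\Theta(\cdot,t_1)$ on the slice $\{e:(e,t_1)\in\cO\}$ with respect to $0$ does not depend on $t_1$. At $t_1=0$ it equals $\pm1$, by \eqref{initial} and \eqref{E}. Therefore the slice at $t_1=t_*$ is nonempty. In other words, for every $t_*<T$ there is $e$ with $\tm(e)>t_*$ and $N(e,t_*)<\eps$.

We let $t_*\nearrow T$ and pass to a convergent subsequence of these parameters. By the argument used for $\overline\cO$, the limit $e$ satisfies $\tm(e)\geq T$ and
\begin{equation}\label{final}
|u-\bar u|\leq\eps\vr^{-\gamma}\leq C\eps\vr^\eta\,\bar u\qquad\mbox{in }[0,T)\times\overline\Omega .
\end{equation}
Where $d\leq r_1/2$ we have $\bar u=\lambda^{-\alpha}U(d/\lambda)$. Elsewhere both of these functions, as well as $\vr$, are comparable to $1$. Since $\lambda^{-\alpha}=(T-t)^{-1/q}$, we obtain \eqref{asym}. In particular $\tm(e)=T$, and the blowup set is $\{x_1,\dots,x_J\}$.

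If $d(x)>0$, then \eqref{hol} shows that $\phi(t,x)$ has a limit as $t\nearrow T$. We also have $\lambda^{-\alpha}U(d/\lambda)\to Ld^{-\alpha}$ as $\lambda\to0$. Hence $u(T,x)$ exists, and $u(T,x)=Ld(x)^{-\alpha}(1+O(d(x)^\eta))$.

Finally, $u_0$ has the required mass. By \eqref{close} and \eqref{final},
\[
\|u_0-\tilde u_0\|_{L^p(\Omega)}\leq\frac{\eps_0}2+T^\kappa\|d^{-\gamma}\|_{L^p(\Omega)}\leq\eps_0
\]
for all sufficiently small $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Both models satisfy \eqref{H} with $\delta=1$. For \eqref{vf} we have $a_0=1+k$, $S_0=1$ and $m=q=1-k$. If $q>0$, then \eqref{range} holds in the stated ranges, and we apply Theorem \ref{main_theorem} with $\tilde u_0\equiv M/|\Omega|$. If $q\leq0$, then $S$ is bounded and $a$ decays at most algebraically, so all solutions are global by \cite{W19}.
\end{proof}

\end{document}
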